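\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\T{{\mathbb T}}
\def\Vl{{\mathbb V}_\ell}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Automatic integrality for modular forms on exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
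We show that the Fourier coefficients of a cuspidal quaternionic modular form on $E_6$, $E_7$ or $E_8$, of any weight and level, generate a finitely generated abelian group. Hence the cusp forms have a basis with coefficients in the ring of integers of a number field, and congruences between them can be tested on finitely many coefficients. Integral bases also exist on $G_2$ and $F_4$ in weight at least $21$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper shows that the Fourier coefficients of quaternionic cusp forms on exceptional groups have bounded denominators. These groups have no Shimura varieties, so no geometric $q$-expansion principle is available. We use instead an \emph{automatic integrality} theorem, a counterpart over $\Z$ of Pollack's automatic convergence theorems \cite{PolExc,PolHol}.

\subsection{Quaternionic modular forms}
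Our conventions are those of \cite{PolQDS,PolExc}. Let $C$ be a composition algebra over $\Q$ whose norm is positive-definite, and put $J=H_3(C)$. We write $N$ for the cubic norm on $J$, $(\,,\,)$ for the trace pairing, $X^\#$ for the adjoint, and $X\times Y=(X+Y)^\#-X^\#-Y^\#$. The quaternionic group $G=G_J$ has rational rank four, and is of type $F_4$, $E_6$, $E_7$ or $E_8$ according as $\dim C=1,2,4$ or $8$. The same construction with $J=\Q$ gives the split group $G_2$.

Let $P=M_PN_P$ be the Heisenberg parabolic subgroup of $G$, and $H$ the derived group of $M_P$. The abelianization of $N_P$ is $W=\Q\oplus J\oplus J\oplus\Q$. It carries the $H$-invariant forms
\begin{align*}
\langle (a,b,c,d),(a',b',c',d')\rangle&=ad'-(b,c')+(c,b')-da',\\
q(a,b,c,d)&=(ad-(b,c))^2+4aN(c)+4dN(b)-4(b^\#,c^\#).
\end{align*}
A vector $w=(a,b,c,d)\in W(\R)$ is \emph{positive}, written $w>0$, if $q(w)<0$ and the polynomial
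\[
p_w(Z)=aN(Z)+(b,Z^\#)+(c,Z)+d
\]
has no zero on the tube domain $\{X+iY:Y>0\}\subseteq J(\C)$. This condition is $H(\R)$-invariant.

A maximal compact subgroup $K$ of $G(\R)$ acts on $\Vl=\Sym^{2\ell}(\C^2)$ through a distinguished quotient $\mathrm{SU}(2)/\pm1$. A smooth function $F:G(\R)\to\Vl$ is \emph{quaternionic} if $F(gk)=k^{-1}F(g)$ for $k\in K$ and $F$ is killed by the Schmid operator $D_\ell$ of \cite{PolQDS}. For $\ell\geq1$ and a compact open subgroup $U\subseteq G(\A_f)$, let $S_\ell(U)$ be the finite-dimensional space of $\Vl$-valued cusp forms of level $U$ that are quaternionic on $G(\R)$. The constant term of $\varphi\in S_\ell(U)$ along the center of $N_P$ is
\begin{equation}\label{eqn:FE}
\sum_{w\in W(\Q),\,w>0}a_{w}(g_f)\,\mathcal W_{2\pi w}(g_\infty),
\end{equation}
where the $\mathcal W_{2\pi w}$ are the explicit Whittaker functions of \cite{PolQDS}. The functions $a_w:G(\A_f)\to\C$ are the Fourier coefficients of $\varphi$, and they determine it.

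Pollack proved that, on $F_4$ and $E_n$, the cusp forms have a basis with algebraic Fourier coefficients \cite[Theorem 1.1]{PolExc}. That theorem places no bound on the denominators, or on the degree of the field that the coefficients generate. We bound both.

\begin{theorem}\label{thm:basis}
Suppose that $G$ is of type $E_6$, $E_7$ or $E_8$ and $\ell\geq1$, or that $G$ is of type $G_2$ or $F_4$ and $\ell\geq21$. Let $Y\subseteq G(\A_f)$ be compact. For every $U$ there are a number field $E$ and a basis of $S_\ell(U)$ whose Fourier coefficients $a_w(y)$ lie in $\mathcal O_E$ for all $w\in W(\Q)$ and $y\in Y$.
\end{theorem}

As for elliptic modular forms, some restriction on $y$ is needed, because translation by $M_P(\Q)$ rescales the coefficients. The next statement requires no assumption that the weight is cohomological.

\begin{corollary}\label{cor:Hecke}
Let $G$ and $\ell$ be as in Theorem \ref{thm:basis}, let $U=U_pU^p$, and let $g\in G(\Q_p)$. The eigenvalues of the Hecke operator $[UgU]$ on $S_\ell(U)$ are integral over $\Z[1/p]$.
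\end{corollary}

\subsection{Formal modular forms}
\emph{From here until subsection \ref{subsec:small} we assume $\dim C\geq2$.} Let $J_0\subseteq J$ be the lattice of matrices with entries in a fixed maximal order of $C$, and set $\Lambda_0=\Z\oplus J_0\oplus J_0\oplus\Z$. For $X\in J$ there is a unipotent element $n(X)\in H$ with
\[
n(X)(a,b,c,d)=\bigl(a,\ b+aX,\ c+b\times X+aX^\#,\ d+(c,X)+(b,X^\#)+aN(X)\bigr).
\]
For positive-definite $B\in J$ put
\[
w(B,X,t)=n(X)(0,B,0,-t),\qquad Q_B(X)=-(B,X^\#).
\]
Then $q(w(B,X,t))=-4tN(B)$, and $Q_B$ has signature $(\dim J-1,1)$. If $M\geq1$ is an integer and $B\in M^{-1}J_0$, then $L=MJ_0$ is an even lattice for $Q_B$. Let $L^\vee$ be its dual lattice, and $\rho_B$ the Weil representation on $\C[L^\vee/L]$ by which its theta series transform \cite{Borcherds}.

\begin{definition}\label{def:formal}
A function $\alpha:W(\Q)\to\C$ satisfies the \emph{$Q$-symmetries of weight $\ell$ and level $M$} if it is supported on $M^{-1}\Lambda_0$, it is invariant under $n(L)$, and for every positive-definite $B\in M^{-1}J_0$ the series
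\[
f_X(\tau)=\sum_{t>0}\alpha(w(B,X,t))\,e^{2\pi it\tau},\qquad X\in L^\vee/L,
\]
are the components of a holomorphic modular form on $\Gamma(M)\subseteq\SL_2(\Z)$ of weight $\ell+1-\frac12\dim J$ for the dual of $\rho_B$.

A vector space $\mathcal S$ of functions $W(\Q)\to\C$ is a \emph{space of formal modular forms} of weight $\ell$ if:
\begin{itemize}
\item[(P)] There are an arithmetic subgroup $\Gamma\subseteq H(\Q)$ and a $\Gamma$-stable lattice $\Lambda\subseteq W(\Q)$ such that every $\alpha\in\mathcal S$ is $\Gamma$-invariant and supported on the positive vectors of $\Lambda$.
\item[(Q)] For each $\gamma\in H(\Q)$ and all sufficiently divisible $M$, the functions $w\mapsto\alpha(\gamma^{-1}w)$ with $\alpha\in\mathcal S$ satisfy the $Q$-symmetries of weight $\ell$ and level $M$.
\end{itemize}
\end{definition}

For fixed $g_f$, the functions $w\mapsto a_w(g_f)$ coming from $S_\ell(U)$ form such a space (Proposition \ref{prop:formal}). Our main result is the following.

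\begin{theorem}[Automatic integrality]\label{thm:main}
Let $\mathcal S$ be a space of formal modular forms. There is $D>0$ such that, for every $w\in W(\Q)$, the functional $\alpha\mapsto\alpha(w)$ on $\mathcal S$ is a $\Z$-linear combination of the functionals $\alpha\mapsto\alpha(w')$ with $|q(w')|\leq D$. The abelian group generated by all these functionals is finitely generated.
\end{theorem}

In particular, if $a_w(g_f)$ lies in a given subgroup of $\C$ whenever $|q(w)|\leq D$, then it does so for all $w$. This is a Sturm bound for congruences modulo an arbitrary ideal. It is independent of the ideal, which need not be prime to the level.

\begin{remark}
Our proof does not make $D$ explicit, and it does not identify the field $E$. For $F_4$ the argument for Theorem \ref{thm:main} breaks down at Proposition \ref{prop:smallzero}. We leave $G_2$ and $F_4$ in weights below $21$ open.
\end{remark}

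\subsection{Related work}
For Siegel modular forms, bounded denominators are a consequence of the arithmetic compactification of the moduli space \cite{FC}. In the quaternionic theory, which goes back to \cite{GW,GGS}, the earlier integrality results known to us concern explicitly constructed forms. Examples are the Saito--Kurokawa lifts of \cite{PolSK} and the exceptional theta lifts of \cite{PolG2}. The latter span the cusp forms on $G_2$ of even weight at least $6$, and in level one they are shown there to have an integral structure. For algebraicity results on $\mathrm U(2,n)$ see \cite{HMY,KS}.

Automatic convergence theorems for holomorphic forms are proved in \cite{IPY,BR,Raum,PolHol}, among other places. The quaternionic one \cite{PolExc} uses, in addition to (P) and (Q), a family of symmetries coming from modular forms on $\SO(2,n)$. It controls those forms by a supremum norm estimate, which says nothing about denominators. We do not use that family. From \cite{PolExc} we take Theorem \ref{thm:FJ} below and the algebraicity theorem. The plan of alternating reduction theory with a Sturm bound is also Pollack's \cite{PolExc,PolHol}.

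\subsection{Proof idea}
Up to finitely many choices of cusp, every positive $w$ is $\Gamma$-equivalent to some $w(B,X,t)$. We induct on the least possible value of $N(B)$. A Sturm bound over $\Z$, uniform in $B$, expresses each coefficient of index $B$ through those with $t$ bounded. For these one has $|q(w)|\ll N(B)$. So the induction would close if every $w$ had a representative with $N(B)=o(|q(w)|)$. Classical reduction theory only gives $O(|q(w)|)$.

Two further ingredients bridge the gap. First, the Hasse--Minkowski theorem and a sieve improve $O$ to $o$, except along sequences of $w$ that lie, modulo the arithmetic group, in a fixed rational plane. For such exceptional $w$, the point $X$ is close to a torsion point of bounded order in a real torus $\T_B$ of large volume. Second, we sharpen the Sturm bound: one needs only the coefficients with $X$ near an arbitrarily chosen half of $\T_B$. We choose a half that stays away from those torsion points, and the exceptional vectors are then never needed.

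\subsection{Outline of paper}
Section \ref{sec:prelim} treats the geometry of $W$ and verifies Definition \ref{def:formal} for cusp forms. The reduction theory is in section \ref{sec:reduction}, and the Sturm bound is in section \ref{sec:sturm}. Section \ref{sec:main} combines them and deduces the results stated above.

\section{The Freudenthal space and quaternionic modular forms}\label{sec:prelim}
This section collects what we need about the action of $H$ on $W$ and about Fourier--Jacobi coefficients.

\subsection{Rank one vectors}
We use the following standard facts. The group $H$ is almost simple, with relative root system $C_3$ over both $\Q$ and $\R$. For $s\in\R^\times$ and $m$ in the identity component of the group of norm-preserving automorphisms of $J(\R)$, it has a real point $\mu(s,m)$ acting by
\[
(a,b,c,d)\mapsto(s^3a,\ s\,mb,\ s^{-1}\,{}^tm^{-1}c,\ s^{-3}d).
\]
The element $\mu(-1,1)$ is rational and acts as $-1$.

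Put $v_0=(0,0,0,1)$ and $v_\infty=(1,0,0,0)$. These lie in a single $H(\C)$-orbit, whose elements are said to have \emph{rank one}. Together with $0$, this orbit is a closed cone. The stabilizer of a rank one line is a parabolic subgroup, which acts on the line through all scalars. Hence $H(\Q)$ and $H(\R)$ are transitive on the rational and real rank one vectors, respectively. An arithmetic subgroup has finitely many orbits on rational rank one lines \cite[\S15]{Borel}. A \emph{rank one plane} is a two-dimensional subspace all of whose nonzero vectors have rank one.

Define
\[
h(w,v)=\frac14\left|\frac{d}{ds}q(w+sv)\Big|_{s=0}\right|.
\]
This is $H$-invariant, and is the absolute value of a form that is cubic in $w$ and linear in $v$. We have $\langle w,v_0\rangle=0$ exactly when $w=(0,B,c,d)$, and then $h(w,v_0)=|N(B)|$.

\begin{lemma}\label{lem:positive}
Let $w\in W(\R)$ be positive.
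\begin{enumerate}
\item If $w=(0,B,c,d)$, then $B$ or $-B$ is positive-definite. In the first case $w=w(B,X,t)$ with $t>0$, and $X,t$ are rational if $w$ is.
\item If $v\in W(\R)$ has rank one and $\langle w,v\rangle=0$, then $h(w,v)>0$. In particular, $w$ is not orthogonal to any real rank one plane.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $(B,Z^\#)$ is the limit of $s^{-2}p_w(sZ)$ as $s\to\infty$. By Hurwitz's theorem it vanishes identically or nowhere on the tube domain. Take $Z=iY$. Since $Y^\#$ runs over the whole positive cone, $B$ is semi-definite.

Suppose $N(B)=0$. By the spectral theorem \cite[III.1.2, IV.2.7]{FK} we may assume $B=\mathrm{diag}(0,b_2,b_3)$ with $b_2b_3\geq0$. Then
\[
q(w)=(B,c)^2-4(B^\#,c^\#)=(b_2c_{22}-b_3c_{33})^2+4b_2b_3\,c_{23}\overline{c_{23}}\geq0,
\]
a contradiction. So $B$ is definite, and $X\mapsto B\times X$ is invertible. Solving $B\times X=c$ gives (1).

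For (2), move $v$ to $v_0$ and apply (1). On a rank one plane orthogonal to $w$, the function $h(w,\cdot)$ would have a nontrivial zero.
\end{proof}

Set $w_0=(0,1_J,0,-1)$. A positive-definite $B$ can be written $B=\beta\,m1_J$ with $\beta^3=N(B)$. For $t>0$ we then have
\begin{equation}\label{eqn:normal}
w(B,X,t)=\rho\,n(X)\mu(s,m)w_0,\qquad\text{where}\quad \rho s=\beta,\quad\rho s^{-3}=t,\quad\rho^4=tN(B).
\end{equation}

Since $Q_B(B)=-3N(B)<0$, the form $Q_B$ is positive-definite on the $Q_B$-orthogonal complement of $B$. Let $\|X\|_B^2$ be the value of $Q_B$ on the projection of $X$ to this complement. This is a Euclidean norm on $J(\R)/\R B$, and
\begin{equation}\label{eqn:scale}
\|X\|_B=\beta^{1/2}\|m^{-1}X\|_{1_J}.
\end{equation}

\subsection{Quadrics}
Identify $H_2(C)$ with the lower right block of $J$, so that $X^\#=\det(X)e_{11}$ for $X\in H_2(C)$. Put
\[
V_0=\{(a,X,ce_{11},0):a,c\in\Q,\ X\in H_2(C)\}\subseteq W,
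\]
with quadratic form $Q=\det(X)-ac$. This space has signature $(2,\dim C+2)$ and rational Witt index two. Its nonzero isotropic vectors have rank one: those with $a\neq0$ equal $a\,n(X/a)v_\infty$, and they are dense among all of them. We transport $Q$ to each translate $gV_0$.

\begin{lemma}\label{lem:xpositive}
Let $w>0$ and $g\in H(\Q)$. The vector $x\in gV_0(\R)$ that represents the functional $\langle w,\cdot\rangle$ on $gV_0(\R)$ satisfies $Q(x)>0$.
\end{lemma}
\begin{proof}
Otherwise $x^\perp$ contains a totally isotropic real plane, contrary to Lemma \ref{lem:positive}(2).
\end{proof}

\begin{lemma}\label{lem:rank3}
Let $W'\subseteq W$ be a rational subspace of dimension at least three. For some $g\in H(\Q)$, the pairing $\langle\,,\,\rangle$ on $W'\times gV_0$ has rank at least three.
\end{lemma}
\begin{proof}
Suppose not. As $H(\Q)$ is Zariski dense, the rank is at most two for all $g\in H(\R)$. Take independent $u_1,u_2,u_3\in W'$ and define $f:J(\R)\to\R^3$ by $f(Z)=(\langle u_j,n(Z)v_\infty\rangle)_j$. Its components are linearly independent polynomials, because the vectors $n(Z)v_\infty$ span $W$.

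Let $e_1,e_2$ be primitive idempotents of $J(\R)$. Then $e_1+e_2$ is semi-definite of norm zero. By the spectral theorem, an element of $\Aut(J(\R))^0$ moves it, and therefore both $e_1$ and $e_2$, into the lower right block. So $n(Z)v_\infty$, $n(Z+e_1)v_\infty$ and $n(Z+e_2)v_\infty$ lie in one real translate of $V_0$. Since $e_j^\#=0$, the map $f$ is affine in the direction $e_j$. It follows that
\[
f(Z)\wedge\partial_{e_1}f(Z)\wedge\partial_{e_2}f(Z)=0.
\]
Primitive idempotents span $J(\R)$, so this identity holds for arbitrary $e_1,e_2$.

Thus the Zariski closure of the image of $f$ in $\mathbf P^2$ has dimension at most one. It is irreducible and is not contained in a line. In particular it is not a point, so $f(Z)\wedge\partial_ef(Z)\neq0$ for some $Z$ and some primitive idempotent $e$. But then the closure of the image of $Z+\R e$ is a line, which is a contradiction.
\end{proof}

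\subsection{Fourier coefficients of cusp forms}
The group $G$ has a maximal parabolic subgroup whose Levi factor contains a long root $\SL_2$ as a normal subgroup. Pollack computes the Fourier--Jacobi coefficients along this parabolic as follows.

\begin{theorem}[{\cite[Theorem 1.2(1) and \S5]{PolExc}}]\label{thm:FJ}
Let $\varphi\in S_\ell(U)$, let $g_f\in G(\A_f)$, and let $B\in J$ be positive-definite. Let $\omega$ be the Weil representation of $\widetilde{\SL}_2(\A_f)$ on the Schwartz space of $J(\A_f)$ for the quadratic form $(B,X^\#)$. For each Schwartz function $\phi$ there is a holomorphic cusp form of weight $\ell+1-\frac12\dim J$ on $\widetilde{\SL}_2(\A)$ whose $t$-th Fourier coefficient at $r\in\widetilde{\SL}_2(\A_f)$ is
\[
\int_{J(\A_f)}a_{(0,B,0,-t)}(n(x)\overline r g_f)\,(\omega(r)\phi)(x)\,dx.
\]
Here $\overline r$ is the image of $r$ in $\SL_2(\A_f)$.
\end{theorem}

\begin{proposition}\label{prop:formal}
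Fix $g_f\in G(\A_f)$. As $\varphi$ runs over $S_\ell(U)$, the functions $\alpha(w)=a_w(g_f)$ form a space of formal modular forms.
\end{proposition}
\begin{proof}
For $\gamma\in H(\Q)$, automorphy gives $a_w(\gamma_fg_f)=a_{\gamma^{-1}w}(g_f)$. Also, $a_w(g_f)=0$ unless the character attached to $w$ is trivial on $N_P(\A_f)\cap g_fUg_f^{-1}$. These two facts give (P). Since $g_f$ is arbitrary, they also reduce (Q) to the case $\gamma=1$.

Take $M$ so divisible that every $\alpha$ is supported on $M^{-1}\Lambda_0$, and that $g_fUg_f^{-1}$ contains both $n(L\otimes\widehat\Z)$ and the level $M$ subgroup of $\SL_2(\widehat\Z)$. Apply Theorem \ref{thm:FJ} to the characteristic function of $-X+L\otimes\widehat\Z$, for $X\in L^\vee$. Up to the volume of $L\otimes\widehat\Z$, the expansion at $r=1$ is $f_X$. If $\overline r$ lies in the level $M$ subgroup, the expansion at $r$ for $\phi$ equals the expansion at $1$ for $\omega(r)\phi$. Hence $(f_X)$ transforms under $\Gamma(M)$ by the Weil representation of $(L,-Q_B)$, which is the dual of $\rho_B$.
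\end{proof}

\section{Reduction theory}\label{sec:reduction}
Given a positive vector $w$, we look for an integral rank one vector $v$ with $\langle w,v\rangle=0$ and $h(w,v)$ small. Fix a Euclidean norm $|\cdot|$ on $W(\R)$, and let $\Gamma_0\subseteq H(\Q)$ be an arithmetic subgroup preserving $\Lambda_0$.

\subsection{Rank one planes}
The first bound comes from Siegel sets.

\begin{lemma}\label{lem:planes}
There is a bounded positive function $\delta$ on $\Gamma_0\backslash H(\R)$ with the following properties.
\begin{enumerate}
\item For every $\epsilon>0$, the set where $\delta\geq\epsilon$ is relatively compact.
\item Suppose $w=\rho gw_0$ is positive and lies in $k\Lambda_0$, where $\rho>0$, $g\in H(\R)$ and $k\in\Q_{>0}$. Then there is a rank one $v\in\Lambda_0$ with $\langle w,v\rangle=0$ and $h(w,v)\ll\rho^4\delta(g)/k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi_0$ be the rank one plane spanned by $v_\infty$ and $(0,e_{33},0,0)$. Define $\delta(g)$ as the minimum of $|g^{-1}(v_1\wedge v_2)|$, where $v_1,v_2$ is a basis of $\Pi\cap\Lambda_0$ and $\Pi$ runs over the $H(\Q)$-translates of $\Pi_0$.

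In standard coordinates for $C_3$, the plane $\Pi_0$ is the sum of the weight spaces for $(1,1,1)$ and $(1,1,-1)$. It is therefore stable under a minimal rational parabolic subgroup, which acts on $\wedge^2\Pi_0$ by $\chi=(2,2,0)$. This character is a combination of the three simple roots with strictly positive coefficients. Finitely many rational translates of a Siegel set cover $\Gamma_0\backslash H(\R)$ \cite[\S13]{Borel}. On each of them $\delta\ll\chi(a)^{-1}$, where $a$ is the torus component. This proves that $\delta$ is bounded, and it proves (1).

For (2), choose $v_1,v_2$ attaining the minimum and put $v=k^{-1}(\langle w,v_2\rangle v_1-\langle w,v_1\rangle v_2)$. This vector lies in $\Lambda_0$ and is orthogonal to $w$. It is nonzero by Lemma \ref{lem:positive}(2). Up to sign, $g^{-1}v$ is $\rho/k$ times the contraction of $g^{-1}(v_1\wedge v_2)$ with $w_0$. Hence $h(w,v)=\rho^3h(w_0,g^{-1}v)\ll\rho^4\delta(g)/k$.
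\end{proof}

\subsection{Small zeros of quadratic forms}
In this subsection $(V,Q)$ is a fixed nondegenerate rational quadratic space, with a Euclidean norm and a lattice $V_\Z$ on which $Q$ is integral. We write $(u,y)=Q(u+y)-Q(u)-Q(y)$. The following lemma and its proof are essentially due to Cassels \cite{Cassels}.

\begin{lemma}\label{lem:cassels}
If a subgroup $\Xi\subseteq V_\Z$ contains a nonzero isotropic vector, then it contains one of length $\ll\covol(\Xi)$.
\end{lemma}
\begin{proof}
We may assume that $\Xi$ has rank $r\geq2$. Let $u$ be a shortest nonzero isotropic vector in $\Xi$. By Minkowski's theorem there is $y\in\Xi\setminus\R u$ at distance $d\ll(\covol(\Xi)/|u|)^{1/(r-1)}$ from $\R u$. We may arrange that $|y|\leq|u|/2+d$.

The vector $u'=Q(y)u-(u,y)y\in\Xi$ is isotropic. It is unchanged when a real multiple of $u$ is added to $y$, so $|u'|\ll d^2|u|$. If $u'\neq0$, minimality gives $d\gg1$. If $u'=0$, then $y$ is isotropic, and minimality gives $d\geq|u|/2\gg1$. In both cases $|u|\ll\covol(\Xi)$.
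\end{proof}

We need to improve on this bound for hyperplanes.

\begin{proposition}\label{prop:smallzero}
Suppose $V$ has signature $(2,n)$ with $n\geq4$, and rational Witt index two. Let $x_i\in V$ be nonzero vectors such that $x_i/|x_i|$ converges to a vector on which $Q$ is positive. Assume that no two-dimensional rational subspace contains $x_i$ for infinitely many $i$. Put $\Xi_i=x_i^\perp\cap V_\Z$. Then, along a subsequence, $\Xi_i$ contains a nonzero isotropic vector of length $o(\covol\Xi_i)$.
\end{proposition}
\begin{proof}
We drop the index $i$. Let $r=n+1\geq5$, and let $1\ll\lambda_1\leq\dots\leq\lambda_r$ be the successive minima of $\Xi$. Their product is $\asymp\covol\Xi$. We have $\lambda_{r-1}\to\infty$, since otherwise infinitely many $x_i$ would be orthogonal to the same $n$ independent vectors.

Let $T\subseteq\Xi$ be the saturation of the span of vectors realizing $\lambda_1,\lambda_2,\lambda_3$. We will find $y\in\Xi$ with $|y|\ll\lambda_3^{1/2}\lambda_r$ such that $T+\Z y$ is isotropic over $\Q$. Lemma \ref{lem:cassels} then gives an isotropic vector of length
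\[
\ll\lambda_1\lambda_2\lambda_3^{3/2}\lambda_r\ll\lambda_{r-1}^{-1/2}\covol\Xi,
\]
as required. If the discriminant $\Delta$ of $T$ is zero, we can take $y=0$. So assume $0<|\Delta|\ll\lambda_3^6$. By the Hasse--Minkowski theorem it suffices to make $T+\Z y$ isotropic at every place. Let $\Sigma$ be the fixed finite set of primes that divide the discriminant of $V_\Z$ or are at most $2\cdot3^r$.

\emph{The real place.} For large $i$ the lattice $\Xi$ has signature $(1,n)$, so $Q$ takes a negative value on $T$. It is enough that $Q(y)>0$.

\emph{Primes $p\in\Sigma$.} Pass to a subsequence along which the direct summands $T\otimes\Z_p\subseteq\Xi\otimes\Z_p$ of $V_\Z\otimes\Z_p$ converge, to $T_\infty\subseteq\Xi_\infty$ say. A hyperplane in a space of Witt index at least two is spanned by isotropic vectors, and its radical has dimension at most one. So there are $z_\infty\in T_\infty$ and an isotropic $y_\infty\in\Xi_\infty$ with $(z_\infty,y_\infty)\neq0$. They span a hyperbolic plane over $\Q_p$, and so does any sufficiently close pair. Hence there is an integer $A$, independent of $i$ and divisible only by primes in $\Sigma$, with the following property. For large $i$, all $y$ in a suitable coset of $A\Xi$ work at every $p\in\Sigma$.

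\emph{Primes $p\notin\Sigma$ with $p\nmid\Delta$.} Here $T$ is unimodular of rank three, so it is already isotropic.

\emph{Primes $p\notin\Sigma$ with $p\mid\Delta$.} Let a bar denote reduction modulo $p$. The radical of $\overline\Xi$ has dimension at most one, and that of $\overline T$ is nonzero. If some $z$ lies in the radical of $\overline T$ but not in that of $\overline\Xi$, set $f_p(y)=(z,y)$. Otherwise $\overline T$ is the sum of the radical of $\overline\Xi$ and a nondegenerate plane. In that case let $f_p(y)$ be the value of $Q$ on the component of $y$ orthogonal to this plane. Either way, $f_p$ is a nonzero polynomial of degree at most two on $\overline\Xi$. If $f_p(y)\neq0$, then $Q$ has a nonsingular zero on $\overline T+\mathbf F_p\overline y$, and Hensel's lemma applies.

It remains to satisfy these conditions together. Let $\nu$ be the number of primes of the last kind, and put $Y=(2+2\cdot3^r)^\nu+1$. Then $Y\ll_\epsilon|\Delta|^\epsilon$ for every $\epsilon>0$, so $Y^{3^r}\ll\lambda_3^{1/2}$. Choose a basis $b_0,\dots,b_{r-1}$ of $\Xi$ with $|b_j|\ll\lambda_r$, and consider
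\[
y(c)=y_0+A\sum_{j=0}^{r-1}c^{3^j}b_j,\qquad c=1,\dots,Y.
\]
The hyperplanes $\Xi\otimes\R$ converge to one of signature $(1,n)$. So we can choose $y_0$ in the required coset of $A\Xi$, with $|y_0|\ll Y^{3^r}\lambda_r$, such that $Q(y(c))>0$ for all these $c$.

By uniqueness of base three expansions, $f_p(y(c))$ is a nonzero polynomial in $c$ of degree less than $3^r$. Its number of roots $\nu_p$ in $\mathbf F_p$ therefore satisfies $\nu_p\leq3^r\leq p/2$. By inclusion--exclusion, the number of $c\leq Y$ avoiding all the roots is at least
\[
Y\prod_p(1-\nu_p/p)-\prod_p(1+\nu_p)\geq2^{-\nu}Y-(1+3^r)^\nu>0.
\]
Any such $c$ gives the desired vector $y=y(c)$.
\end{proof}

\subsection{The exceptional vectors}
Say that $X\in J(\R)$ is \emph{$(B,R)$-generic} if $\|X-b/k\|_B\geq R$ for all $b\in J_0$ and all integers $1\leq k\leq R$.

\begin{proposition}\label{prop:reduction}
Fix an integer $M\geq1$ and real numbers $\kappa,\epsilon>0$. There is $R$ with the following property. Suppose $w=w(B,X,t)\in M^{-1}\Lambda_0$ is positive, with $B>0$, $N(B)\geq R$ and $t\leq\kappa$, and suppose $X$ is $(B,R)$-generic. Then there is a rank one $v\in\Lambda_0$ with $\langle w,v\rangle=0$ and $h(w,v)\leq\epsilon N(B)$.
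\end{proposition}
\begin{proof}
Suppose $w_i=w(B_i,X_i,t_i)$ is a counterexample for $R=i$, for each $i\geq1$. Write $w_i=\rho_ig_iw_0$ with $g_i=n(X_i)\mu(s_i,m_i)$, as in \eqref{eqn:normal}. We pass to subsequences freely, and implied constants do not depend on $i$. Every rank one $v\in\Lambda_0$ orthogonal to $w_i$ satisfies
\begin{equation}\label{eqn:bad}
h(w_i,v)>\epsilon\rho_i^4/t_i\gg\rho_i^4.
\end{equation}

\emph{Step 1: compactness.} Let $k_i$ be the largest rational number with $w_i\in k_i\Lambda_0$, so $k_i\geq1/M$. Comparing \eqref{eqn:bad} with Lemma \ref{lem:planes} gives $k_i\ll t_i\delta(g_i)$. Therefore
\[
k_i\ll1,\qquad t_i\gg1,\qquad\delta(g_i)\gg1.
\]
In particular $\rho_i\to\infty$. Moreover $g_i=\gamma_ig_i'$ with $\gamma_i\in\Gamma_0$ and $g_i'$ convergent in $H(\R)$. The vectors $w_i'=\gamma_i^{-1}w_i=\rho_ig_i'w_0$ also satisfy \eqref{eqn:bad}.

\emph{Step 2: the $w_i'$ lie in a plane.} Let $W'$ be a rational subspace of least dimension containing infinitely many $w_i'$, and discard the other terms. Each proper rational subspace of $W'$ then contains only finitely many terms. We have $\dim W'\geq2$, because $k_i$ is bounded and $\rho_i\to\infty$.

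Suppose $\dim W'\geq3$. Take $V=gV_0$ as in Lemma \ref{lem:rank3}, put $V_\Z=V\cap\Lambda_0$, and rescale $Q$ to be integral on $V_\Z$. Let $x_i\in V$ represent $\langle w_i',\cdot\rangle$. By Lemma \ref{lem:xpositive}, $Q$ is positive on the limit of $x_i/\rho_i$. The map $W'\to V$ has rank at least three, so no rational plane contains infinitely many $x_i$. Since $\langle w_i',V_\Z\rangle\subseteq M^{-1}\Z$, the lattice $x_i^\perp\cap V_\Z$ has covolume $\ll\rho_i$.

As $\dim C+2\geq4$, Proposition \ref{prop:smallzero} applies. It gives rank one vectors $v_i\in\Lambda_0$ orthogonal to $w_i'$ with $|v_i|=o(\rho_i)$. Then $h(w_i',v_i)\ll\rho_i^3|v_i|=o(\rho_i^4)$, contrary to \eqref{eqn:bad}. Hence $\dim W'=2$.

\emph{Step 3: $X_i$ is not generic.} The primitive vector of $\Lambda_0$ on the line $\Q w_i'$ has length $\gg\rho_i$. Complete it to a basis of the fixed lattice $W'\cap\Lambda_0$ by a vector $u_i$. Then $u_i$ is at distance $\ll1/\rho_i$ from $\R w_i'$. Write $\gamma_iu_i=(a_i,b_i,c_i,d_i)\in\Lambda_0$. The vector
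\[
(g_i')^{-1}u_i=g_i^{-1}\gamma_iu_i=\bigl(s_i^{-3}a_i,\ s_i^{-1}m_i^{-1}(b_i-a_iX_i),\ *,\ *\bigr)
\]
is at distance $\ll1/\rho_i$ from $\R w_0$. Using \eqref{eqn:normal} and \eqref{eqn:scale}, we get
\[
|a_i|\ll s_i^3/\rho_i=t_i^{-1}\ll1,\qquad
\|b_i-a_iX_i\|_{B_i}\ll\beta_i^{1/2}s_i/\rho_i=t_i^{-1/2}\ll1.
\]

If $a_j=0$ for some $j$, then the fixed rank one vector $\gamma_j^{-1}v_0$ is orthogonal to all of $W'$. It satisfies $h(w_i',\gamma_j^{-1}v_0)\ll\rho_i^3$, contrary to \eqref{eqn:bad}. So the $a_i$ are bounded nonzero integers, and $\|X_i-b_i/a_i\|_{B_i}$ is bounded. For large $i$ this contradicts the genericity of $X_i$.
\end{proof}

\section{Integral Sturm bound}\label{sec:sturm}
We now prove a Sturm bound over $\Z$ for the vector-valued forms of Definition \ref{def:formal}. Write $e(x)=e^{2\pi ix}$ and $I_M=[\SL_2(\Z):\Gamma(M)]$. We use two classical facts about scalar modular forms of integral weight $k$ on $\Gamma(M)$. First, they have a basis with coefficients in $\Z$ \cite[\S12.3]{DI}. Second, suppose such a form has $\mathfrak p$-integral coefficients in a number field and is nonzero modulo $\mathfrak p$. Then its reduction contains a term $e(t\tau)$ with $t\leq kI_M/12$ \cite{Sturm}. Here $\mathfrak p$ may divide $M$.

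\subsection{Jacobi forms modulo $p$}
Let $(L_1,Q)$ be a positive-definite even lattice of rank $r$, and let $k$ be a positive integer. Let $\mathcal M$ be the space of holomorphic modular forms $f=(f_\xi)_{\xi\in L_1^\vee/L_1}$ on $\Gamma(M)$ of weight $k-r/2$ for the dual Weil representation. Write $f_\xi=\sum_{t\geq0}c(\xi,t)e(t\tau)$. By the theta decomposition, the transformation law of $f$ is equivalent to that of
\[
\Phi(\tau,z)=\sum_{\xi\in L_1^\vee}\sum_{t\geq0}c(\xi,t)\,e\bigl((t+Q(\xi))\tau+(\xi,z)\bigr)
\]
as a Jacobi form of weight $k$ and index $L_1$ on $\Gamma(M)$. The next lemma is well known; for $M=1$ see \cite{McGraw}.

\begin{lemma}\label{lem:Zbasis}
The space $\mathcal M$ has a basis with coefficients in $\Z$.
\end{lemma}
\begin{proof}
Let $\vartheta=\sum_ne(n^2\tau)$. This function has no zeros on the upper half-plane, and it is invertible as a power series over $\Z$. Both $f_\xi^2$ and one of $f_\xi$, $\vartheta f_\xi$ are congruence forms of integral weight. So for $\sigma\in\Aut(\C)$, the series $f_\xi^\sigma$ is holomorphic on the upper half-plane and at the cusps. Likewise, if $f_\xi$ has rational coefficients, it has bounded denominators.

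Let $E_2=1-24e(\tau)-\cdots$ be the Eisenstein series of weight two. The modular transformation law of $\Phi$ says that the degree $j$ Taylor coefficients of $\exp(-E_2(\tau)Q(2\pi iz)/12)\Phi(\tau,z)$, in the variable $2\pi iz$, are modular of weight $k+j$ on $\Gamma(M)$. This condition is stable under $\Aut(\C)$. Hence the finite-dimensional space $\mathcal M$ is stable under $\Aut(\C)$, and so it has a rational basis. Clear denominators.
\end{proof}

If $f\in\mathcal M$ has integer coefficients, not all divisible by the prime $p$, set
\[
\ord_p(f,\lambda)=\min\{t+Q(\xi-\lambda):\xi\in L_1^\vee,\ p\nmid c(\xi,t)\}.
\]
This is a continuous function of $\lambda\in(L_1\otimes\R)/L_1$. It is a version modulo $p$ of the order function of Gritsenko, Skoruppa and Zagier \cite{GSZ}. We bound it by restricting to torsion points, a method used for vanishing orders in \cite{BR} and, modulo $p$, in \cite{RW}.

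\begin{lemma}\label{lem:mean}
The mean value of $\ord_p(f,\cdot)$ on $(L_1\otimes\R)/L_1$ is at most $kI_M/12$.
\end{lemma}
\begin{proof}
Let $n\neq p$ be a large prime. Let $\lambda,\lambda'$ run over the points of $n^{-1}L_1$ in a fixed fundamental parallelepiped for $L_1$, and put
\[
\Phi_{\lambda,\lambda'}(\tau)=e(Q(\lambda)\tau)\Phi(\tau,\lambda'-\lambda\tau)=\sum_{\xi,t}c(\xi,t)\,e((\xi,\lambda'))\,e\bigl((t+Q(\xi-\lambda))\tau\bigr).
\]
These are holomorphic modular forms of weight $k$, and $\Gamma(M)$ permutes them up to roots of unity, as in \cite[Theorem 1.3]{EZ}. So some power of the product of the nonzero ones is a modular form on $\Gamma(M)$.

Fix a prime $\mathfrak p$ of $\Z[e(1/n)]$ above $p$. For a nonzero series over this ring, let $\ord$ denote the least exponent at which the $\mathfrak p$-adic valuation of the coefficient is minimal. This is nonnegative on our series, and it is additive in products. Divide the above power by a power of $p$ so that it is nonzero modulo $\mathfrak p$. Sturm's theorem then gives
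\begin{equation}\label{eqn:sum}
\sum_{\Phi_{\lambda,\lambda'}\neq0}\ord\Phi_{\lambda,\lambda'}\leq n^{2r}kI_M/12.
\end{equation}

Fix $\lambda$. All coefficients of $\Phi_{\lambda,\lambda'}$ with exponent below $\ord_p(f,\lambda)$ are divisible by $p$. The coefficient with that exponent is a Laurent polynomial in $r$ variables, evaluated at the tuple of $n$-th roots of unity determined by $\lambda'$. This polynomial is nonzero modulo $p$, and its degree is bounded independently of $n$ and $\lambda$. The $n$-th roots of unity are distinct modulo $\mathfrak p$, so the polynomial vanishes modulo $\mathfrak p$ for only $O(n^{r-1})$ values of $\lambda'$. For all other $\lambda'$ we have $\ord\Phi_{\lambda,\lambda'}=\ord_p(f,\lambda)$. Now \eqref{eqn:sum} yields
\[
(1-O(1/n))\,n^{-r}\sum_\lambda\ord_p(f,\lambda)\leq kI_M/12.
\]
Let $n\to\infty$.
\end{proof}

\subsection{The bound}
Return to $L=MJ_0$ and a positive-definite $B\in M^{-1}J_0$. Let $\mathcal M_B$ be the space of vector-valued modular forms that appears in Definition \ref{def:formal}, and denote its coefficient functionals by $c(X,t)$. Give the torus
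\[
\T_B=J(\R)/(\R B+L)
\]
the flat metric $\|\cdot\|_B$.

\begin{theorem}[Integral Sturm bound]\label{thm:sturm}
Put $\kappa=(\ell+4)I_M/6$. Let $\Omega\subseteq\T_B$ be a measurable set containing at least half of the volume. Then every $c(X,t)$ is a $\Z$-linear combination of those $c(X',t')$ for which $t'\leq\kappa$ and $X'$ is within distance $\sqrt\kappa$ of $\Omega$.
\end{theorem}
\begin{proof}
We first replace $L$ by a definite lattice with the same discriminant form. The vector $u=M^2B$ lies in $L$, and $Q_B(u)$ is a negative integer. The $E_8$ lattice represents every positive integer primitively, so it has a primitive vector $u'$ with $Q(u')=-Q_B(u)$. Then $u+u'$ is isotropic in $L\oplus E_8$, and it pairs to $1$ with some vector of $E_8$. It therefore splits off a unimodular hyperbolic plane. Thus
\[
L_1=(u+u')^\perp/\Z(u+u')
\]
is positive-definite and even, of rank $\dim J+6$, and $L_1^\vee/L_1\simeq L^\vee/L$. So $\mathcal M_B$ is the space $\mathcal M$ attached to $L_1$, with $k=\ell+4$.

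Projection to the first summand induces a linear surjection $\pi:L_1\otimes\R\to J(\R)/\R B$, and hence a surjective homomorphism $(L_1\otimes\R)/L_1\to\T_B$. For a vector orthogonal to $u+u'$, the components along $u$ and $u'$ contribute opposite amounts to its norm. Hence $Q(\lambda)\geq\|\pi(\lambda)\|_B^2$. If $\xi\in L_1^\vee$ corresponds to $X\in L^\vee/L$, then $\pi(\xi)=X$ in $\T_B$.

By Lemma \ref{lem:Zbasis}, the functionals $c(X,t)$ generate a free abelian group of finite rank, whose $\Z$-dual is the lattice of forms with integer coefficients. Suppose the functionals in the statement generate a proper subgroup. Then there are a prime $p$ and an integral form $f\not\equiv0\pmod p$ on which they all vanish modulo $p$. For this $f$ we have $\ord_p(f,\lambda)>\kappa$ whenever $\pi(\lambda)\in\Omega$. The mean value of $\ord_p(f,\cdot)$ then exceeds $\kappa/2=kI_M/12$, contrary to Lemma \ref{lem:mean}.
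\end{proof}

\begin{lemma}\label{lem:volume}
Fix $M$ and $R$. If $N(B)$ is sufficiently large, the $(B,R)$-generic points make up at least half of the volume of $\T_B$.
\end{lemma}
\begin{proof}
Write $B=\beta\,m1_J$. The lattice $m^{-1}L$ has covolume independent of $B$, and it contains $M^2\beta1_J$. So its image in $J(\R)/\R1_J$ has covolume $\gg\beta^{-1}$. By \eqref{eqn:scale}, the volume of $\T_B$ is $\gg\beta^{(\dim J-3)/2}$, which tends to infinity. The non-generic points are covered by at most $R(RM)^{\dim J}$ balls of radius $R$, whose total volume is bounded.
\end{proof}

\section{Automatic integrality}\label{sec:main}
We can now prove the results of the introduction.

\subsection{The groups of type $E$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma$ and $\Lambda$ be as in (P). Only positive $w\in\Lambda$ need be considered. For such $w$ put
\[
h(w)=\min\{h(w,v):v\in\Lambda\text{ of rank one},\ \langle w,v\rangle=0\}.
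\]
Such a $v$ exists in every rational rank one plane. The function $h$ is $\Gamma$-invariant. Its values are positive by Lemma \ref{lem:positive}, and they are rational with bounded denominators. We may therefore induct on $h(w)$.

Choose a finite set $F\subseteq H(\Q)$, stable under multiplication by $\mu(-1,1)$, such that every primitive rank one vector of $\Lambda$ is carried to $v_0$ by an element of $F\Gamma$. Choose $M$ so that, for all $\gamma\in F$, condition (Q) holds at level $M$ and
\[
M\Lambda_0\subseteq\gamma\Lambda\subseteq M^{-1}\Lambda_0.
\]
Let $\kappa$ be as in Theorem \ref{thm:sturm}, and let $R$ be given by Proposition \ref{prop:reduction} with $\epsilon=1/(2M)$. By Lemma \ref{lem:volume} there is $N_0\geq R$ such that, if $N(B)\geq N_0$, the set $\Omega_B$ of $(B,R+\sqrt\kappa)$-generic points has at least half the volume of $\T_B$. Put $D=4\kappa N_0$.

Let $w\in\Lambda$ be positive. A vector $v$ attaining $h(w)$ is primitive. After replacing $w$ and $v$ by $\Gamma$-translates, Lemma \ref{lem:positive} gives $\gamma\in F$ with
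\[
\gamma v=\pm v_0,\qquad\gamma w=w(B,X,t),\qquad B>0,\qquad N(B)=h(w).
\]
Here $X\in L^\vee$, because $B\times X\in M^{-1}J_0$. By (Q), there is a linear map $\mathcal S\to\mathcal M_B$ under which $c(X',t')$ pulls back to evaluation at
\[
w'=\gamma^{-1}w(B,X',t').
\]
This evaluation is zero unless $w'$ is a positive vector of $\Lambda$.

If $N(B)<N_0$, apply Theorem \ref{thm:sturm} with $\Omega=\T_B$. It expresses evaluation at $w$ as an integer combination of evaluations at vectors $w'$ with $|q(w')|=4t'N(B)\leq D$.

If $N(B)\geq N_0$, apply Theorem \ref{thm:sturm} with $\Omega=\Omega_B$. For the $w'$ that occur, $t'\leq\kappa$ and $X'$ is $(B,R)$-generic. Proposition \ref{prop:reduction} gives a rank one $v'\in\Lambda_0$ orthogonal to $\gamma w'$, with $h(\gamma w',v')\leq N(B)/(2M)$. Since $M\gamma^{-1}v'\in\Lambda$, we obtain $h(w')\leq h(w)/2$. The inductive hypothesis applies to each $w'$, and the first assertion follows.

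Finally, $q$ takes only finitely many values in $[-D,0)$ on $\Lambda$. The set $q\neq0$ is a single orbit of $H(\C)\times\C^\times$, so each nonzero level set of $q$ is a finite union of closed $H(\C)$-orbits. A closed orbit meets $\Lambda$ in finitely many $\Gamma$-orbits \cite[Theorem 6.9]{BHC}. This gives finite generation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basis} for $E_6$, $E_7$ and $E_8$]
By \cite[Theorem 1.1]{PolExc} and averaging over $U$, the space $S_\ell(U)$ has a basis with algebraic Fourier coefficients. The set $Y$ meets finitely many cosets of $U$. By Proposition \ref{prop:formal} and Theorem \ref{thm:main}, the coefficients $a_w(y)$ of the basis elements generate a finitely generated subgroup of $\overline\Q$. This subgroup lies in a number field $E$, and a nonzero integer multiplies it into $\mathcal O_E$.
\end{proof}

\subsection{The groups $G_2$ and $F_4$}\label{subsec:small}
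Let $G$ be simply connected of type $E_6$. Let $G'\subseteq G$ be the subgroup of type $G_2$ or $F_4$ attached to $J'=\Q1_J$ or $J'=H_3(\Q)$. The construction in \cite{PolQDS} gives $G'$ and $G$ compatible Cartan involutions and Heisenberg parabolics, and the same distinguished $\mathrm{SU}(2)$. So quaternionic functions restrict to quaternionic functions. Put $K'=K\cap G'(\R)$.

The components of a quaternionic function on $G'(\R)$ generate a quotient of a fixed $(\mathfrak g',K')$-module whose $K'$-types lie in $\bigoplus_{j\geq0}\Sym^{2\ell+j}(\C^2)\otimes\Sym^j(W_{J'})$; compare \cite{GW}. The type $\Vl$ occurs once in this module. Hence quaternionic functions have an infinitesimal character and are real analytic. Moreover, when $K'$ acts on the space of these functions by left translation, $\Vl$ has multiplicity at most one. Recall also that a quaternionic modular form is cuspidal exactly when it is bounded \cite[\S3.1]{PolExc}. Thus cusp forms on $G$ restrict to cusp forms on $G'$.

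The next argument is of the kind introduced by Burger and Sarnak \cite{BS}.

\begin{lemma}\label{lem:restrict}
If $\ell\geq21$, every weight $\ell$ cusp form on $G'$ is the restriction of a weight $\ell$ cusp form on $G$.
\end{lemma}
\begin{proof}
Let $\pi$ be the quaternionic discrete series representation of $G(\R)$ with minimal $K$-type $\Vl$ \cite{GW}. Its Harish-Chandra parameter is $\varrho+(\ell-10)\theta$, where $\theta$ is the highest root and $\varrho$ is half the sum of the positive roots. This parameter pairs to at least $\ell-9$ with each positive noncompact coroot $\alpha^\vee$. Since $\frac12\sum_{\eta>0}|\langle\eta,\alpha^\vee\rangle|=11<\ell-9$, the representation $\pi$ is integrable \cite{HS}.

For $\xi\in\Vl$ let $\Psi_\xi(g)$ be the projection of $\pi(g)^{-1}\xi$ to $\Vl$. This is an integrable quaternionic function. It satisfies $\Psi_\xi(1)=\xi$ and $\Psi_\xi(k^{-1}g)=\Psi_{k\xi}(g)$ for $k\in K$.

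By strong approximation we may work on $\Gamma'\backslash G'(\R)$ for a congruence subgroup $\Gamma'$. Choose congruence subgroups $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ of $G(\Q)$ with intersection $\Gamma'$. For $g_0\in G'(\R)$ put
\[
P_j(g)=\sum_{\gamma\in\Gamma_j}\Psi_\xi(g_0^{-1}\gamma g).
\]
By a theorem of Harish-Chandra, $\Psi_\xi$ is fixed by left convolution with some compactly supported smooth function. So the sum of the norms of the terms is $\ll\|\Psi_\xi\|_1$, uniformly in $g$ and $j$. Thus each $P_j$ is a cusp form on $G$.

Suppose a weight $\ell$ cusp form $\varphi'$ for $\Gamma'$ is orthogonal to the restrictions of all the $P_j$. Letting $j\to\infty$ and unfolding gives
\[
\int_{G'(\R)}\bigl(\varphi'(g_0g),\Psi_\xi(g)\bigr)\,dg=0.
\]
By multiplicity one, the $\Vl$-isotypic part of $g\mapsto\varphi'(g_0g)$ under left translation by $K'$ is the restriction of $\Psi_{\varphi'(g_0)}$. So the integral is a positive multiple of $(\varphi'(g_0),\xi)$. As $g_0$ and $\xi$ are arbitrary, $\varphi'=0$. The restrictions therefore span the finite-dimensional space of weight $\ell$ cusp forms for $\Gamma'$.
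\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basis} for $G_2$ and $F_4$]
Let $w\mapsto w'$ be the symplectic projection $W_J\to W_{J'}$. The formula for the Whittaker functions \cite[\S3.2]{PolExc} shows that $\mathcal W_{2\pi w}$ restricts to $\mathcal W_{2\pi w'}$. By \eqref{eqn:FE}, the $w'$-th coefficient of $\varphi|_{G'}$ at $y\in G'(\A_f)$ is $\sum_{w\mapsto w'}a_w(y)$.

This sum is finite. Indeed, Hurwitz's theorem and compactness of the unit sphere give $|w|\ll|p_w(i1_J)|$ for positive $w$. The value $p_w(i1_J)$ depends only on $w'$, and the $w$ that contribute lie in a lattice.

So restriction preserves the property of having coefficients in $\mathcal O_E$ on $Y$. By Lemma \ref{lem:restrict} and the case of $E_6$, applied to the compact set $YU$, each element of $S_\ell(U)$ is a linear combination of cusp forms on $G'$ with coefficients in some $\mathcal O_E$ on $YU$. Summing their translates over $U$, modulo an open subgroup that fixes them, gives a spanning set of $S_\ell(U)$ with coefficients in $\mathcal O_E$ on $Y$. Extract a basis.
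\end{proof}

\subsection{Hecke eigenvalues}
Now let $G$ and $\ell$ be as in Theorem \ref{thm:basis}.

\begin{proof}[Proof of Corollary \ref{cor:Hecke}]
By the Iwasawa decomposition and finiteness of class numbers, there is a compact set $Y$ with $G(\A_f)=N_P(\A_f)M_P(\Q)_fY$. Let $\nu$ be the similitude character of $M_P$, and $w\cdot\gamma$ the action of $M_P$ on the characters of $N_P$. For $n\in N_P(\A_f)$ and $\gamma\in M_P(\Q)$, the formula for $\mathcal W_{2\pi w}$ gives
\[
a_w(n\gamma_fy)=\zeta\,\nu(\gamma)^{-\ell-1}a_{w\cdot\gamma}(y),
\]
where $\zeta$ is a root of unity. If $y\in Y$ and $n\gamma_fy\in YG(\Q_p)$, then the prime-to-$p$ component of $n\gamma_f$ lies in a fixed compact set. Hence $\nu(\gamma)$ lies in a fixed finite union of cosets of $p^\Z$.

Let $\mathcal O$ be the integral closure of $\Z[1/p]$ in $\overline\Q$. Let $\mathcal L\subseteq S_\ell(U)$ consist of the forms whose coefficients on $YG(\Q_p)$ lie in $\mathcal O$. This module is stable under $[UgU]$. By Theorem \ref{thm:basis} and the previous paragraph, it spans the $\overline\Q$-structure of $S_\ell(U)$. It is contained in a finitely generated $\mathcal O$-module, because finitely many coefficients on $Y$ determine a form. So each eigenvalue of $[UgU]$ is algebraic, and its powers have a common denominator over $\mathcal O$. It therefore lies in $\mathcal O$.
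\end{proof}

\end{document}
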